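\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\B}{\mathrm{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Lie}{\mathrm{Lie}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Spec}{Spec}
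\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}[section]

\begin{document}
\title[The elliptic nilpotent cone]{Log canonical singularities and the elliptic nilpotent cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the locus of unstable $G$-bundles on an elliptic curve, for $G$ simple and simply connected, has semi log canonical singularities. This is the elliptic counterpart of the rationality of the singularities of the nilpotent cone. For any reductive group we show that the closures of the Harder--Narasimhan strata are Du Bois, and that the normalized closure of any point of the moduli stack forms a log canonical pair with its boundary. All three results follow from an isotropy statement for degenerating families of bundles.
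\end{abstract}

\maketitle

\section*{Introduction}

This paper describes the singularities which occur along the unstable locus in the moduli stack of principal bundles on an elliptic curve. We work over $\bC$.

\subsection*{The nilpotent cone}

Let $G$ be a simple simply connected group of rank $r$. The nilpotent cone in $\g=\Lie(G)$ is cut out by $r$ basic invariant polynomials. It is a normal complete intersection by Kostant \cite{Kos} and has rational singularities by Hesselink \cite{Hes}. In codimension two these are the Kleinian singularities of Brieskorn and Slodowy. One consequence of rationality, found by Eisenbud and Frenkel in the appendix to \cite{Mus1}, is that all jet schemes of the nilpotent cone are complete intersections.

Hinich \cite{Hin} and Panyushev \cite{Pan} extended this to all nilpotent orbits: the normalization of an orbit closure is Gorenstein with rational singularities. The reason is that the symplectic form on the orbit has no poles on a resolution.

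\subsection*{Bundles on an elliptic curve}

Let $E$ be an elliptic curve and $\Bun_G$ the stack of $G$-bundles on $E$. This stack plays the role of the adjoint quotient for the loop group of $G$. The invariant polynomials are replaced by Looijenga's theta functions $\theta_0,\dots,\theta_r$ \cite{Loo}, and their common zero scheme
\[\cN=\{\theta_0=\dots=\theta_r=0\}\subset\Bun_G\]
consists of the unstable bundles. We call it the \emph{elliptic nilpotent cone}.

The semistable part of $\Bun_G$ is locally modeled on adjoint quotients of reductive groups (see \cite{BZN} and \cite{FGL}), so the classical theorems apply there. They fail along $\cN$. Helmke and Slodowy \cite{HS1,HS2} studied the singularities of $\cN$ at subregular bundles. In types $D_5,E_6,E_7,E_8$ they found simple elliptic singularities, which are not rational, and in other types the singularities may be non-isolated. Grojnowski and Shepherd-Barron \cite{GSB} and Davis \cite{Dav1,Dav2} constructed an elliptic Grothendieck--Springer resolution and used it to describe the subregular slices.

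There are infinitely many strata beyond the subregular ones, and one may ask what replaces the theorems of Hesselink, Hinich and Panyushev there. For $G=SL_2$ the local models are cones over secant varieties of elliptic normal curves, and Ein, Niu and Park \cite{ENP} showed that these secant varieties are log canonical Calabi--Yau varieties. As far as we know, the question has remained open for general $G$. Here is the answer for $\cN$ (Theorem \ref{thm:cone} and Corollary \ref{cor:jets}).

\begin{theorm}
Let $G$ be simple and simply connected.

The elliptic nilpotent cone is reduced and semi log canonical, and its jet schemes are local complete intersections. The pair $(\Bun_G,\sum_i\dv\theta_i)$ is log canonical.
\end{theorm}

The next statements (Theorems \ref{thm:points} and \ref{thm:strata}) hold for all reductive groups and all degrees. In particular, they apply to vector bundles.

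\begin{theorm}
Let $G$ be connected and reductive.

If $\cZ$ is the normalization of the closure of a $\bC$-point of $\Bun_G$ and $\partial\cZ$ is its reduced boundary divisor, then $(\cZ,\partial\cZ)$ is log canonical.

Every union of closures of Harder--Narasimhan strata in $\Bun_G$ is seminormal and Du Bois.
\end{theorm}

Simple elliptic singularities show that ``log canonical'' cannot be improved to ``log terminal''. Nor can ``seminormal'' be improved to ``normal'', even for a single stratum (Example \ref{ex:nonnormal}).

\subsection*{Logarithmic poles}

The stack $\Bun_G$ has a 1-shifted symplectic structure \cite{PTVV}. We only need an elementary consequence of it. If a bundle degenerates over a discrete valuation ring, the torsion in the first cohomology of its adjoint bundle carries a perfect alternating pairing. We prove (Theorem \ref{thm:isotropy}) that for a generically constant family the logarithmic vector fields on the base map to an isotropic submodule. Informally, the symplectic forms on the orbits have at most logarithmic poles. An isotropic submodule has at most half of the total length, and this inequality turns out to say that log discrepancies are non-negative.

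To prove isotropy we reduce to a Borel subgroup $B$ on a blow-up and then pass to its torus quotient $T$. This uses the isotropic structure on the correspondence $\B G\leftarrow\B B\rightarrow\B T$, which Safronov \cite{Saf} showed to be Lagrangian. Borel reductions are used in a similar way in Ginzburg's proof \cite{Gin} that the global nilpotent cone is Lagrangian.

It may be possible to obtain the first theorem by computing discrepancies on the resolution of \cite{Dav1}. Our argument does not use that resolution.

\subsection*{Structure of the paper}

Section \ref{sect:background} collects what we need about singularities and about $\Bun_G$. In Section \ref{sect:linking} we define the pairing and prove the isotropy theorem. Section \ref{sect:singularities} applies it to closures of points, to the elliptic nilpotent cone and to the Harder--Narasimhan strata, and closes with some examples.

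\section{Singularities and bundles}
\label{sect:background}

In this section we fix notation and state the results which we quote. We refer to \cite{Kol1} for singularities of pairs. Unless stated otherwise, $G$ is a connected reductive group.

\subsection{Log canonical singularities}
\label{sect:lc}

A \emph{divisorial ring} is the local ring $R$ of a smooth variety at a prime divisor. We write $t$ for a uniformizer, $k$ for the residue field, $F$ for the fraction field, $v$ for the valuation and $\ell$ for the length of $R$-modules. Let $\Lambda$ be the module of $\bC$-derivations of $R$ which preserve $tR$. It is dual to the module $\Omega^1_R(\log)$, which is free on $\d t/t,\d y_1,\dots,\d y_{n-1}$, where the $y_i$ lift a transcendence basis of $k$.

A \emph{finite extension} $R'$ of $R$ is a localization at a maximal ideal of the integral closure of $R$ in a finite extension of $F$. It is again divisorial. The forms above remain a basis of $\Omega^1_{R'}(\log)$, so $\Lambda'=\Lambda\otimes R'$. Under base change lengths and valuations are multiplied by the ramification index.

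Let $Z$ be a normal variety and $\Delta$ an effective divisor such that $m(K_Z+\Delta)$ is Cartier. A divisor over $Z$ gives a divisorial ring $R$ with $F=\bC(Z)$ and a morphism $\Spec R\rightarrow Z$. Its log discrepancy is
\begin{equation}
\label{eq:discrepancy}
A(v)=\tfrac{1}{m}\,v\big(\sigma(\lambda^{\otimes m})\big),
\end{equation}
where $\sigma$ is a local generator of $\cO(m(K_Z+\Delta))$ and $\lambda$ generates $\det\Lambda$. For $Z$ smooth and $\Delta=0$ we get $A(v)=\ell\big((T_Z\otimes R)/\Lambda\big)$.

\begin{defn}
The pair $(Z,\Delta)$ is \emph{log canonical} if $A(v)\geq 0$ for all $v$. If $\fa$ is an ideal on a smooth variety $Z$, the pair $(Z,\fa^c)$ is log canonical if $A(v)\geq c\,v(\fa)$ for all $v$. The center of a valuation for which equality holds is a \emph{log canonical center}.
\end{defn}

A reduced Gorenstein scheme is \emph{semi log canonical} if it has only nodes in codimension one and its normalization together with the conductor is log canonical. We use adjunction and its inversion in the following form (\cite{Kaw}, \cite[Section 4.1]{Kol1}, \cite[Chapters 2 and 4]{Kol2}).

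\begin{thm}
\label{thm:adjunction}
If $X$ is normal and Gorenstein, $D\subset X$ is a Cartier divisor and $(X,D)$ is log canonical, then $D$ is semi log canonical.

If a regular sequence $f_0,\dots,f_r$ on a smooth variety $U$ has a semi log canonical zero scheme, then $(U,\sum\dv f_i)$ is log canonical near this scheme.
\end{thm}

The next result is due to Ambro \cite{Amb} and Koll\'ar--Kov\'acs \cite{KK}.

\begin{thm}
\label{thm:DuBois}
Any union of log canonical centers of a log canonical pair, with its reduced structure, is seminormal and Du Bois.
\end{thm}

This also applies to a log canonical pair $(Z,\fa^c)$ with $c<1$. Indeed, locally we may replace $\fa$ by the divisor of a general element of $\fa$. The pair stays log canonical and keeps its log canonical centers.

All these notions are local in the smooth topology, so they make sense for algebraic stacks.

\subsection{The moduli stack}
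\label{sect:stack}

Fix a nonzero holomorphic one-form $\d z$ on $E$ and let $(-,-)$ be the trace form of a faithful representation of $G$. It is non-degenerate on $\g$ and on the Lie algebra of every torus in $G$. For a $G$-bundle $\cP$ Serre duality gives
\[H^0(E,\ad\cP)\cong H^1(E,\ad\cP)^*.\]
Hence the line bundle $\cD=\det R\Gamma(E,\ad)^{-1}$ on $\Bun_G$ has fibers
\begin{equation}
\label{eq:fiber}
\cD_\cP\cong\big(\det H^1(E,\ad\cP)\big)^{\otimes 2}.
\end{equation}

The stack $\Bun_G$ is smooth. A \emph{chart} is a smooth morphism $U\rightarrow\Bun_G$ from a smooth connected variety. If $\cP$ is the corresponding bundle on $E\times U$ and $p$ is the projection to $U$, the Kodaira--Spencer map $\kappa$ fits into an exact sequence
\begin{equation}
\label{eq:KS}
T_{U/\Bun_G}\longrightarrow T_U\stackrel{\kappa}\longrightarrow R^1p_*\ad\cP\longrightarrow 0
\end{equation}
compatible with any base change. The points of $U$ where $\cP$ is isomorphic to a given bundle form a smooth locally closed subvariety whose tangent spaces are the kernels of $\kappa$.

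We denote by $\fa\subset\cO_{\Bun_G}$ the base ideal of the complete linear system of $\cD$.

\begin{lm}
\label{lm:generation}
The ideal $\fa$ is trivial on the semistable locus.
\end{lm}
\begin{proof}
The determinant of an adjoint bundle is canonically trivial. So for a line bundle $\eta$ of degree zero we have $\det R\Gamma(E,\ad\otimes\eta)^{-1}\cong\cD$. The canonical section of this line bundle is nonzero exactly where the cohomology vanishes. If $\cP$ is semistable, then $\ad\cP$ is semistable of degree zero, so it is an iterated extension of line bundles of degree zero. Thus $\ad\cP\otimes\eta$ has no cohomology for general $\eta$.
\end{proof}

The following is well known (see \cite{Las} and \cite{Fra}), and we include the short proof.

\begin{lm}
\label{lm:family}
Every connected component of $\Bun_G$ contains a family of semistable bundles parametrized by an abelian variety $Y$, whose Kodaira--Spencer map is injective at all points and bijective at the general point.
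\end{lm}
\begin{proof}
The unstable locus has positive codimension, so the component contains a polystable bundle $\cQ$. Its automorphism group is reductive; let $S$ be a maximal torus in it and $\fs=\Lie(S)$. Let $Y$ be the abelian variety of $S$-bundles of degree zero. Twisting $\cQ$ by a Poincar\'e bundle gives a family $\cQ_\eta$, $\eta\in Y$, with
\[\ad\cQ_\eta=\bigoplus_\chi(\ad\cQ)_\chi\otimes\eta_\chi,\]
where $\chi$ runs over the weights of $S$. The summands are semistable of degree zero, so $\cQ_\eta$ is semistable.

The Kodaira--Spencer map is induced by $\fs\otimes\cO_E\subset\ad\cQ_\eta$. This inclusion is split by the orthogonal complement, so the map is injective. For general $\eta$ the summands with $\chi\neq 0$ have no cohomology, and then $H^0(E,\ad\cQ_\eta)=H^0(E,\ad\cQ)^S=\fs$. Therefore, $H^1(E,\ad\cQ_\eta)$ has dimension $\dim Y$.
\end{proof}

Finally, here are the facts about theta functions which we use. See \cite{LS} for the first part, \cite{Loo}, \cite{Las} and \cite{Dav1} for the second, and \cite{FM} and \cite{HS1} for the third.

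\begin{thm}
\label{thm:Looijenga}
Let $G$ be simple and simply connected, of rank $r$ and with dual Coxeter number $h$.
\begin{enumerate}
\item The Picard group of $\Bun_G$ has a generator $\Theta$ with $\Theta^{2h}\cong\cD$.
\item The ring $\bigoplus_n H^0(\Bun_G,\Theta^n)$ is a polynomial ring on generators $\theta_0,\dots,\theta_r$ of degrees $g_0=1,g_1,\dots,g_r$, where $\sum g_i=h$. Its projective spectrum is the moduli space of semistable bundles, and a general point of this space corresponds to a single isomorphism class.
\item The common zero scheme $\cN$ of the $\theta_i$ is supported on the unstable locus and has codimension $r+1$.
\end{enumerate}
\end{thm}

\section{The linking form}
\label{sect:linking}

Throughout this section $R$ is a divisorial ring and $\cP$ is a $G$-bundle on $E_R=E\times\Spec R$. We set $H=H^1(E_R,\ad\cP)$, denote its torsion submodule by $M$ and put $\overline{H}=H/M$. We have a Kodaira--Spencer map $\kappa_\cP\colon\Lambda\rightarrow H$.

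\subsection{Duality}

Cover $E$ by the complements $V_0,V_1$ of two distinct points. For a function $f$ on $(V_0\cap V_1)_F$ let $\Tr f\in F$ be the residue of $f\d z$ at the first point. It vanishes if $f$ extends to $(V_0)_F$ or to $(V_1)_F$, and it lies in $R$ if $f$ is defined over $R$.

An element $m\in M$ is represented by a section $a$ of $\ad\cP$ over $(V_0\cap V_1)_R$ which can be written as $a=b_1-b_0$, where $b_i$ is a section over $(V_i)_F$.

\begin{defn}
The \emph{linking form} $\lk\colon M\times M\rightarrow F/R$ is
\[\lk(m,m')=\Tr(b_0,a')=\Tr(b_0,b_1').\]
\end{defn}

\begin{lm}
\label{lm:linking}
The linking form is well defined, perfect and alternating. For a submodule $I\subset M$ we have $2\ell(M/I)\geq\ell(M)$ if $I$ is isotropic, and $2\ell(M/I)\leq\ell(M)$ if $M/I$ is cyclic.
\end{lm}
\begin{proof}
Relative duality gives $H^0(E_R,\ad\cP\otimes N)\cong\Hom_R(H,N)$ for every $R$-module $N$. Take $N=F/R$. The pair $(b_0,b_1)$ defines an element on the left which corresponds to the functional $a'\mapsto\Tr(b_0,a')$. Now divide both sides by their maximal divisible submodules. On the left the connecting homomorphism identifies the quotient with $M$, and on the right we get $\Hom_R(M,F/R)$. So $\lk$ is well defined and perfect. It is alternating since
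\[2\Tr(b_0,b_1)=-\Tr(a,a)\in R.\]

It follows that an isotropic submodule has length at most $\ell(M)/2$. If $M/I$ is cyclic, its dual $I^\perp$ is cyclic, hence isotropic.
\end{proof}

Taking $N=R$ we get $H^0(E_R,\ad\cP)\cong\overline{H}^*$. As the determinant of the torsion module $M$ is $t^{-\ell(M)}R\subset F$, the identification \eqref{eq:fiber} over $F$ gives
\begin{equation}
\label{eq:lattice}
\cD_\cP=t^{-\ell(M)}(\det\overline{H})^{\otimes 2}\subset\big(\det(H\otimes F)\big)^{\otimes 2}.
\end{equation}

\subsection{A relative Chern class}

Let $X$ be a regular projective model of $E_F$ over $R$ whose special fiber $X_k$ is a reduced nodal curve. We write $\Omega^p_{\log}$ for the sheaf of absolute $p$-forms $\Omega^p_{X/\bC}(\log X_k)$. There is an exact sequence
\begin{equation}
\label{eq:logforms}
0\rightarrow\cO_X\otimes_R\Omega^1_R(\log)\rightarrow\Omega^1_{\log}\rightarrow\omega_{X/R}\rightarrow 0.
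\end{equation}
All connections below are absolute, i.e. taken over $\bC$.

Connections on a $G$-bundle form an affine space over the one-forms with values in the adjoint bundle, on which the pairing $(\alpha\wedge\beta)$ is alternating. So a closed polygon of connections has an area
\[\Area(\nabla_1,\dots,\nabla_n)=\sum_{i\in\mathbf{Z}/n}\big((\nabla_i-\nabla)\wedge(\nabla_{i+1}-\nabla)\big).\]
This is a two-form which does not depend on the auxiliary connection $\nabla$.

Let $\cQ$ and $\cQ^0$ be $G$-bundles on $X$ identified over $E_F$. Choose an open cover $W_i$ of $X$ together with logarithmic connections $\nabla_i$ on $\cQ|_{W_i}$ and $\nabla^0_i$ on $\cQ^0|_{W_i}$. On the generic fiber of $W_i\cap W_j$ put
\[c_{ij}=\Area(\nabla_i^0,\nabla_i,\nabla_j,\nabla_j^0).\]
Then $c_{ji}=-c_{ij}$ and
\[c_{ij}+c_{jl}+c_{li}=\Area(\nabla_i,\nabla_j,\nabla_l)-\Area(\nabla^0_i,\nabla^0_j,\nabla^0_l).\]
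Both terms on the right are sections of $\Omega^2_{\log}$. So we get a class
\[c(\cQ,\cQ^0)\in H^1(X,\Omega^2_{\log}\otimes_R F/R),\]
a relative version of the second Chern character in Hodge cohomology. It does not depend on the choices, since two covers with connections are both refinements of their disjoint union.

\begin{prop}
\label{prop:vanishing}
Suppose $\cQ$ and $\cQ^0$ have reductions to a Borel subgroup $B$ which agree over $E_F$. Then $c(\cQ,\cQ^0)=0$.
\end{prop}
\begin{proof}
Let $T$ be the torus quotient of $B$. The two induced $T$-bundles agree over $E_F$, so they differ by a divisor supported on $X_k$ with coefficients in the cocharacter lattice. Therefore, they have the same logarithmic connections.

Choose the $W_i$ to be affine and pick such a $T$-connection on each of them. Lift it to logarithmic $B$-connections $\nabla_i$ and $\nabla_i^0$ on the two reductions. The form $(-,-)$ on $\Lie(B)$ is pulled back from $\Lie(T)$; this is the isotropic structure of \cite{Saf}. So $c_{ij}$ can be computed from the induced $T$-connections. These form a quadrilateral of the shape $(x,x,y,y)$, which has zero area.
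\end{proof}

\subsection{Isotropy}

We can now prove the statement on which the rest of the paper depends.

\begin{thm}
\label{thm:isotropy}
Let $\cP^0$ be a $G$-bundle on $E_R$ isomorphic to $\cP$ over $E_F$, and let $\Lambda_0\subset\Lambda$ be a direct summand on which $\kappa_{\cP^0}$ vanishes. Then $\kappa_\cP(\Lambda_0)$ is an isotropic submodule of $M$.
\end{thm}
\begin{proof}
The two Kodaira--Spencer maps agree over $F$, so $\kappa_\cP(\Lambda_0)\subset M$.

All the data are compatible with finite extensions $R'$ of $R$, and $F/R\rightarrow F'/R'$ is injective. So we may replace $R$ by a finite extension. We may then assume that $\cP_F$ has a $B$-reduction. It gives a section over $E_F$ of the projective morphism
\[(\cP/B)\times_{E_R}(\cP^0/B)\rightarrow E_R.\]
Apply semistable reduction to the closure of this section. After another finite extension we get a model $\pi\colon X\rightarrow E_R$ as in the previous subsection on which the reduction extends to both pullbacks. By Proposition \ref{prop:vanishing} we have $c(\pi^*\cP,\pi^*\cP^0)=0$.

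Let us compute this class in a different way. Regard elements of $\Lambda$ as vector fields on the product $E_R$. Since $\kappa_{\cP^0}$ vanishes on $\Lambda_0$, a basis of $\Lambda_0$ lifts to global invariant vector fields on $\cP^0$. Since $\Lambda_0$ is a direct summand, we can complete these lifts to logarithmic connections $\nabla_i^0$ on $\cP^0$ over $(V_i)_R$ for $i=0,1$. Thus $\nabla_1^0-\nabla_0^0$ vanishes on $\Lambda_0$. Choose any connections $\nabla_i$ on $\cP$ over $(V_i)_R$ and pull everything back to the cover $\pi^{-1}((V_i)_R)$ of $X$.

Let $\xi,\xi'\in\Lambda_0$ and put $b_i=(\nabla_i-\nabla_i^0)(\xi)$ and $b_i'=(\nabla_i-\nabla_i^0)(\xi')$. Then $b_1-b_0=(\nabla_1-\nabla_0)(\xi)$ represents $\kappa_\cP(\xi)$, and similarly for $\xi'$. Using $\nabla_0^0$ as the auxiliary connection we find
\[c_{01}(\xi,\xi')=(b_0,b_1')-(b_0',b_1),\]
and so
\begin{equation}
\label{eq:trace}
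\Tr c_{01}(\xi,\xi')\equiv 2\lk\big(\kappa_\cP(\xi),\kappa_\cP(\xi')\big)\pmod R.
\end{equation}

On the other hand, consider the composition
\[\Omega^2_{\log}\stackrel{\wedge\d z}\longrightarrow\Omega^3_{\log}\longrightarrow\Omega^2_R(\log)\otimes_R\omega_{X/R}\longrightarrow\omega_{X/R},\]
where the second map comes from \eqref{eq:logforms} and the third is contraction with $\xi$ and $\xi'$. On the generic fiber it sends $\beta$ to $\beta(\xi,\xi')\d z$. As the class of $c_{01}$ vanishes, the class of $c_{01}(\xi,\xi')\d z$ in $H^1(X,\omega_{X/R}\otimes F)$ maps to zero in $H^1(X,\omega_{X/R}\otimes F/R)$. It therefore comes from $H^1(X,\omega_{X/R})$, where the trace takes values in $R$. Hence both sides of \eqref{eq:trace} are zero.
\end{proof}

\section{Singularities in the moduli stack}
\label{sect:singularities}

In this section we turn Theorem \ref{thm:isotropy} into bounds on log discrepancies. Given a chart $U$ and a morphism $\Spec R\rightarrow U$ with $R$ divisorial, we let $\cP$ be the induced bundle and keep the notation $H,M,\overline{H}$. We also put
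\[T_R=T_U\otimes R,\qquad T_R'=\ker(T_R\rightarrow\overline{H}).\]
By \eqref{eq:KS} the module $T'_R$ is a direct summand of $T_R$ which surjects onto $M$.

\subsection{Closures of points}

Fix a $G$-bundle $\cQ$ on $E$. It defines a locally closed substack $\B\Aut(\cQ)\subset\Bun_G$. Let $\cZ$ be the normalization of its closure and $\partial\cZ$ the sum of the prime divisors in the complement of $\B\Aut(\cQ)$.

For a chart $U$ denote the pullbacks of $\B\Aut(\cQ)$, $\cZ$ and $\partial\cZ$ by $O$, $Z$ and $\partial Z$. Put $\cL=\omega_U^{\otimes 2}\otimes\cD$. The normal bundle of $O$ has fibers $H^1(E,\ad\cQ)$, so \eqref{eq:fiber} gives an isomorphism
\begin{equation}
\label{eq:volume}
\cL|_O\cong\omega_O^{\otimes 2}.
\end{equation}

\begin{thm}
\label{thm:points}
The isomorphism \eqref{eq:volume} extends to an isomorphism
\[\cL|_Z\cong\cO_Z\big(2(K_Z+\partial Z)\big),\]
and the pair $(\cZ,\partial\cZ)$ is log canonical.
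\end{thm}
\begin{proof}
Consider a divisor over a component of $Z$, with ring $R$. Since $T_R'\otimes F=T_O\otimes F$, the module $\Lambda$ is a submodule of finite colength in $T_R'$. By \eqref{eq:lattice} we have
\[\cL\otimes R=(\det T_R)^{\otimes-2}\otimes t^{-\ell(M)}(\det\overline{H})^{\otimes 2}=t^{-\ell(M)}(\det T'_R)^{\otimes-2}.\]
So a local generator $\sigma$ of $\cL$, regarded as a bicanonical form through \eqref{eq:volume}, satisfies
\begin{equation}
\label{eq:order}
v\big(\sigma(\lambda^{\otimes 2})\big)=2\ell(T'_R/\Lambda)-\ell(M)
\end{equation}
for a generator $\lambda$ of $\det\Lambda$.

After a finite extension $\cP_F$ becomes isomorphic to $\cQ_F$. Theorem \ref{thm:isotropy}, applied to the constant family $\cP^0=\cQ_R$ and $\Lambda_0=\Lambda$, shows that $I=\kappa_\cP(\Lambda)$ is isotropic after this extension, and hence also before it. The module $T'_R/\Lambda$ surjects onto $M/I$, so \eqref{eq:order} is non-negative by Lemma \ref{lm:linking}.

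Now suppose the divisor is a component $D$ of $\partial Z$. The morphism $Z\rightarrow\cZ$ is smooth, its relative tangent bundle is the pullback of $T_{U/\Bun_G}$, and $\partial Z$ is pulled back from $\cZ$. So the relative vector fields are tangent to $D$. By \eqref{eq:KS} this means that $\Lambda$ contains the kernel of $T'_R\rightarrow M$, i.e. $T'_R/\Lambda\cong M/I$.

Moreover, $D\rightarrow U$ is finite, so it is an immersion at the generic point. Hence $\Lambda\otimes k\rightarrow T'_R\otimes k$ has rank $\dim Z-1$ and $T'_R/\Lambda$ is cyclic. By the other inequality in Lemma \ref{lm:linking} the number \eqref{eq:order} is zero. In other words, $\sigma$ has a pole of order exactly two along $D$.

This proves the first claim. By \eqref{eq:discrepancy} the number \eqref{eq:order} is then twice the log discrepancy of $v$ with respect to $(Z,\partial Z)$, which proves the second.
\end{proof}

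\subsection{The elliptic nilpotent cone}

In this subsection $G$ is simple and simply connected. We will realize $\cN$ as the boundary of the closure of a general point.

\begin{thm}
\label{thm:cone}
The substack $\cN\subset\Bun_G$ is reduced and semi log canonical. The pair $(\Bun_G,\sum_{i=0}^r\dv\theta_i)$ is log canonical.
\end{thm}
\begin{proof}
For general $a_1,\dots,a_r\in\bC$ consider the closed substack
\[\cX=\{\theta_i=a_i\theta_0^{g_i}\ \text{ for } i=1,\dots,r\}\subset\Bun_G.\]
Then $\cN$ is cut out in $\cX$ by $\theta_0$. The complement $\cX\setminus\cN$ is a general fiber of the morphism $\{\theta_0\neq 0\}\rightarrow\mathbb{A}^r$ given by the functions $\theta_i/\theta_0^{g_i}$. By generic smoothness and Theorem \ref{thm:Looijenga} it is smooth of codimension $r$ and equal to $\B\Aut(\cQ)$ for a single bundle $\cQ$.

Since $\cN$ has codimension $r+1$, it contains no component of $\cX$. So $\cX$ is a generically smooth local complete intersection. Hence it is reduced and Gorenstein, it is the closure of $\B\Aut(\cQ)$, and $\cN$ is a Cartier divisor on it.

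Let $X$ and $N$ be the pullbacks of $\cX$ and $\cN$ to a chart $U$. Adjunction gives $\omega_X(N)\cong(\omega_U\otimes\Theta^h)|_X$, so
\begin{equation}
\label{eq:adjunction}
\cL|_X\cong\omega_X(N)^{\otimes 2}.
\end{equation}
Over $O$ both \eqref{eq:adjunction} and \eqref{eq:volume} come from isomorphisms, defined on $\B\Aut(\cQ)$, between $\cD$ and the square of the determinant of the normal bundle. Functions on $\B\Aut(\cQ)$ are constant, so the two isomorphisms agree up to a scalar.

Let $\nu\colon Z\rightarrow X$ be the normalization and $C\geq 0$ the conductor divisor, so that $\nu^*\omega_X=\cO_Z(K_Z+C)$. Comparing \eqref{eq:adjunction} with Theorem \ref{thm:points} we get an equality of divisors
\[C+\nu^*N=\partial Z.\]
But $\partial Z$ is reduced, and $\nu^*N$ is an effective integral divisor with the same support. Therefore, $C=0$ and $\nu^*N=\partial Z$. So $X$ is regular in codimension one, hence normal, and $N$ is reduced. By Theorem \ref{thm:points} the pair $(X,N)$ is log canonical, and by Theorem \ref{thm:adjunction} the scheme $N$ is semi log canonical.

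By the second part of Theorem \ref{thm:adjunction} the locus where $(\Bun_G,\sum\dv\theta_i)$ is not log canonical is a closed substack disjoint from $\cN$. Every bundle has a $B$-reduction of nonzero degree \cite{DS} and specializes to the $G$-bundle induced from the associated $T$-bundle, which is unstable. So every non-empty closed substack meets $\cN$, and the locus in question is empty.
\end{proof}

\begin{cor}
\label{cor:jets}
For every chart $U$ and every $m\geq 0$ the jet scheme $J_m(N)$ of $N=\cN\times_{\Bun_G}U$ is a local complete intersection of codimension $(m+1)(r+1)$ in $J_m(U)$.
\end{cor}
\begin{proof}
The product $\theta_0\cdots\theta_r$ lies in the $(r+1)$-st power of the ideal of $N$. So the log canonical threshold of this ideal is at least $r+1$. By \cite{Mus2} the threshold equals
\[\dim U-\sup_m\frac{\dim J_m(N)}{m+1}.\]
Thus $J_m(N)$ has codimension at least $(m+1)(r+1)$, which is the number of its local equations.
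\end{proof}

\subsection{Harder--Narasimhan strata}

We return to a connected reductive group $G$. Recall that $\fa$ is the base ideal of $\cD$. This time we compare a degenerating family with a semistable family instead of a constant one.

\begin{prop}
\label{prop:baseideal}
The pair $(\Bun_G,\fa^{1/2})$ is log canonical.
\end{prop}
\begin{proof}
Consider a divisor over a chart $U$, with ring $R$. We have to show that
\[2\ell(T_R/\Lambda)\geq v(\fa),\]
and for this we may replace $R$ by a finite extension.

Let $Y$ be the family of Lemma \ref{lm:family} for the component containing the image of $U$. The morphism $Y\rightarrow\Bun_G$ is smooth at the general point, so its image contains a dense open substack of this component. After a finite extension $\cP_F$ is thus isomorphic to the bundle given by an $F$-point of $Y$. Since $Y$ is proper, this point extends to $\Spec R$. We get a bundle $\cP^0$ on $E_R$ with semistable special fiber which is identified with $\cP$ over $E_F$. Let $M^0$ and $\overline{H}{}^0$ be the modules attached to $\cP^0$.

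Put $\Lambda_0=\Lambda\cap T'_R$. It is the kernel of $\Lambda\rightarrow H\otimes F$, so it is a direct summand. The map $\kappa_{\cP^0}$ factors through $T_Y\otimes R$, and this free module injects into $H\otimes F$ by Lemma \ref{lm:family}. So $\Lambda_0$ maps to zero in $T_Y\otimes R$ and $\kappa_{\cP^0}$ vanishes on it. Theorem \ref{thm:isotropy} and Lemma \ref{lm:linking} give
\[2\ell(T'_R/\Lambda_0)\geq\ell(M).\]

For two lattices $L,L'$ in an $F$-vector space write $[L:L']=\ell(L/L'')-\ell(L'/L'')$, where $L''$ is a common sublattice. The image $\overline{\Lambda}$ of $\Lambda$ in $H\otimes F$ is a lattice contained in both $\overline{H}$ and $\overline{H}{}^0$. Therefore,
\begin{align*}
2\ell(T_R/\Lambda)&=2\ell(T'_R/\Lambda_0)+2[\overline{H}:\overline{\Lambda}]\\
&\geq\ell(M)+2[\overline{H}:\overline{H}{}^0]\\
&=[\cD_\cP:\cD_{\cP^0}]+\ell(M^0),
\end{align*}
where the last line is \eqref{eq:lattice}. By Lemma \ref{lm:generation} there is a global section $s$ of $\cD$ which generates $\cD_{\cP^0}$. Its values at $\cP$ and $\cP^0$ agree over $F$, so as an element of $\cD_\cP$ it vanishes to order $[\cD_\cP:\cD_{\cP^0}]$. This order is at least $v(\fa)$.
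\end{proof}

The Harder--Narasimhan strata are smooth locally closed substacks of $\Bun_G$. If $\cQ_P$ is the canonical parabolic reduction of $\cQ$, the tangent space to the stratum at $\cQ$ is the image of $H^1(E,\ad\cQ_P)$.

\begin{thm}
\label{thm:strata}
The closure of every unstable Harder--Narasimhan stratum is a log canonical center of $(\Bun_G,\fa^{1/2})$. Consequently, every union of closures of Harder--Narasimhan strata is seminormal and Du Bois.
\end{thm}
\begin{proof}
Let $\cQ$ be an unstable bundle with canonical reduction to $P$. Write $\g=\fu^-\oplus\fl\oplus\fu$, where $\fl$ is the Lie algebra of a Levi subgroup $L\subset P$ and $\fu$ is the nilradical of $\Lie(P)$. We use the same letters for the associated vector bundles. The bundle $\fu$ is filtered by semistable bundles of positive degree, which have no $H^1$ on an elliptic curve. So $\cQ$ reduces to $L$ and
\[H^1(E,\ad\cQ)=H^1(E,\fl)\oplus H^1(E,\fu^-),\qquad H^1(E,\fu^-)\neq 0.\]
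A primitive central cocharacter of $L$ with positive weights on $\fu$ gives a subgroup $\Gm\subset\Aut(\cQ)$.

By the local structure theorem \cite[Theorem 1.1]{AHR} there is a smooth morphism $[U/\Gm]\rightarrow\Bun_G$ and a fixed point $u\in U$ such that the preimage of $\B\Aut(\cQ)$ is $[u/\Gm]$. Then $T_uU\cong H^1(E,\ad\cQ)$ equivariantly. Choose local coordinates $x_i,y_j$ at $u$ which are eigenfunctions, dual to bases of the two summands. With a suitable sign convention the $x_i$ have weight $0$ and the $y_j$ have weights $w_j>0$.

The preimage of the stratum in $U$ is smooth and $\Gm$-stable, and its tangent space at $u$ is the weight zero subspace. So near $u$ it is the fixed locus $\{y=0\}$. Let $v$ be the monomial valuation centered on this locus with $v(y_j)=w_j$. It is a multiple of a divisorial valuation, and $A(v)=\sum w_j$.

Trivialize $\cD$ near $u$ by an eigensection. By \eqref{eq:fiber} it has weight $-2\sum w_j$. A section of $\cD$ on $\Bun_G$ pulls back to an invariant section, so it is given by an eigenfunction of weight $2\sum w_j$. All monomials in the Taylor expansion of this function have the same weight. Hence $v(\fa)=2A(v)$, which proves the first claim.

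The closure of a semistable stratum is a connected component of the smooth stack $\Bun_G$, and a chart meets only finitely many strata. So the second claim follows from Proposition \ref{prop:baseideal} and Theorem \ref{thm:DuBois}.
\end{proof}

\begin{remark}
In particular, the log canonical threshold of $\fa$ equals $1/2$ at every unstable bundle.
\end{remark}

\subsection{Some examples}

Let us spell out two special cases and show that Theorem \ref{thm:strata} is sharp.

\begin{example}
Take $G=PGL_n$ with $n\geq 2$ and a component of $\Bun_G$ of degree prime to $n$. It contains a unique semistable bundle $\cQ$, and $\ad\cQ$ has no cohomology. So $\cQ$ is an open point. Its complement is the zero set of the canonical section of $\cD$, as an unstable bundle has infinitesimal automorphisms. Theorem \ref{thm:points} says that the divisor of this section is twice a reduced divisor, and that this reduced divisor forms a log canonical pair with the component.
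\end{example}

\begin{example}
Let $S$ be a smooth projective surface containing $E$ as an anticanonical divisor and let $G$ be semisimple. By Serre duality $H^2(S,\ad\cP(-E))\cong H^0(S,\ad\cP)^*$. So restriction to $E$ is a smooth morphism on the stack of $G$-bundles on $S$ with finite automorphism group, and all the results of this section pull back to that stack. For instance, consider the bundles on $S$ with a prescribed restriction to $E$. The normalized closure of this locus forms a log canonical pair with its boundary.
\end{example}

\begin{example}
\label{ex:nonnormal}
Let $G=GL_3$ and consider the stratum of bundles $L\oplus W$, where $L$ is a line bundle of degree $1$ and $W$ is stable of rank $2$ and degree $-1$. Take the closure of the locus of pairs $(L\oplus W,L)$ in the stack of vector bundles with a subsheaf of rank one and degree one. It is proper and birational over the closure of the stratum.

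Let $V=L_1\oplus L_2\oplus L_3$, where the degrees are $1,1,-2$ and $L_1\not\cong L_2$. The only such subsheaves of $V$ are $L_1$ and $L_2$. Both lie in the closure, since the complementary summand deforms to a stable bundle. So the fiber over $V$ is disconnected, and the closure of the stratum is not normal at $V$.
\end{example}

\begin{thebibliography}{PTVV}

\bibitem[AHR]{AHR} J. Alper, J. Hall, D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).

\bibitem[Amb]{Amb} F. Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. 240 (2003).

\bibitem[BZN]{BZN} D. Ben-Zvi, D. Nadler, \emph{Elliptic Springer theory}, Compos. Math. 151 (2015).

\bibitem[Dav1]{Dav1} D. Davis, \emph{The elliptic Grothendieck--Springer resolution}, preprint (2019).

\bibitem[Dav2]{Dav2} D. Davis, \emph{On subregular slices of the elliptic Grothendieck--Springer resolution}, Pure Appl. Math. Q. 17 (2021).

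\bibitem[DS]{DS} V. Drinfeld, C. Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. 2 (1995).

\bibitem[ENP]{ENP} L. Ein, W. Niu, J. Park, \emph{Singularities and syzygies of secant varieties of nonsingular projective curves}, Invent. Math. 222 (2020).

\bibitem[Fra]{Fra} D. Fr\u{a}\c{t}il\u{a}, \emph{On the stack of semistable $G$-bundles over an elliptic curve}, Math. Ann. 365 (2016).

\bibitem[FGL]{FGL} D. Fr\u{a}\c{t}il\u{a}, S. Gunningham, P. Li, \emph{The Jordan--Chevalley decomposition for $G$-bundles on elliptic curves}, Represent. Theory 26 (2022).

\bibitem[FM]{FM} R. Friedman, J. Morgan, \emph{Holomorphic principal bundles over elliptic curves II: the parabolic construction}, J. Differential Geom. 56 (2000).

\bibitem[Gin]{Gin} V. Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. 109 (2001).

\bibitem[GSB]{GSB} I. Grojnowski, N. Shepherd-Barron, \emph{Del Pezzo surfaces as Springer fibres for exceptional groups}, Proc. Lond. Math. Soc. 122 (2021).

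\bibitem[HS1]{HS1} S. Helmke, P. Slodowy, \emph{On unstable principal bundles over elliptic curves}, Publ. Res. Inst. Math. Sci. 37 (2001).

\bibitem[HS2]{HS2} S. Helmke, P. Slodowy, \emph{Loop groups, elliptic singularities and principal bundles over elliptic curves}, Banach Center Publ. 62 (2004).

\bibitem[Hes]{Hes} W. Hesselink, \emph{Cohomology and the resolution of the nilpotent variety}, Math. Ann. 223 (1976).

\bibitem[Hin]{Hin} V. Hinich, \emph{On the singularities of nilpotent orbits}, Israel J. Math. 73 (1991).

\bibitem[Kaw]{Kaw} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007).

\bibitem[Kol1]{Kol1} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[Kol2]{Kol2} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.

\bibitem[KK]{KK} J. Koll\'ar, S. Kov\'acs, \emph{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. 23 (2010).

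\bibitem[Kos]{Kos} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).

\bibitem[Las]{Las} Y. Laszlo, \emph{About $G$-bundles over elliptic curves}, Ann. Inst. Fourier 48 (1998).

\bibitem[LS]{LS} Y. Laszlo, C. Sorger, \emph{The line bundles on the moduli of parabolic $G$-bundles over curves and their sections}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997).

\bibitem[Loo]{Loo} E. Looijenga, \emph{Root systems and elliptic curves}, Invent. Math. 38 (1976).

\bibitem[Mus1]{Mus1} M. Musta\c{t}\u{a}, \emph{Jet schemes of locally complete intersection canonical singularities}, with an appendix by D. Eisenbud and E. Frenkel, Invent. Math. 145 (2001).

\bibitem[Mus2]{Mus2} M. Musta\c{t}\u{a}, \emph{Singularities of pairs via jet schemes}, J. Amer. Math. Soc. 15 (2002).

\bibitem[PTVV]{PTVV} T. Pantev, B. To\"en, M. Vaqui\'e, G. Vezzosi, \emph{Shifted symplectic structures}, Publ. Math. IH\'ES 117 (2013).

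\bibitem[Pan]{Pan} D. Panyushev, \emph{Rationality of singularities and the Gorenstein property for nilpotent orbits}, Funct. Anal. Appl. 25 (1991).

\bibitem[Saf]{Saf} P. Safronov, \emph{Symplectic implosion and the Grothendieck--Springer resolution}, Transform. Groups 22 (2017).

\end{thebibliography}

\end{document}
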